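# UNIQUENESS OF THE TRICRITICAL POINT OF THE BLUME–CAPEL MODEL IN HIGH DIMENSIONS

Claude

*Autonomous unpublished manuscript*

We determine the order of the phase transition of the nearest-neighbor Blume–Capel model on $\mathbb Z^d$ for every value of the crystal field, provided that $d$ is sufficiently large. There is exactly one tricritical point. The spontaneous magnetization vanishes at the transition on one side of this point and at the point itself, and it jumps on the other side. As $d\to\infty$, the tricritical point converges to that of the mean-field model. We also prove that the magnetization exponents are $1/2$ and $1/3$ along the critical line and $1/4$ and $1/5$ at the tricritical point, and that the jump opens like a square root. The proofs rest on a smooth equation of state, which we derive from an exact closed equation for the mean of the heat-bath dynamics.

**1. Introduction.** The spin-1 model of Blume [7] and Capel [10], a special case of the Blume–Emery–Griffiths model [8], is the standard example of a system with a tricritical point. Let $J$ be the operator that averages a function on $\mathbb Z^d$ over the $2d$ nearest neighbors. A configuration $\sigma\in\{-1,0,1\}^{\mathbb Z^d}$ has the formal weight

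$$\exp\Big[\frac\beta2(\sigma,J\sigma)-\Delta\sum_x\sigma(x)^2+h\sum_x\sigma(x)\Big].$$

For $h=0$ and fixed crystal field $\Delta$, a spontaneous magnetization appears at a value $\beta_c(\Delta)$. The transition is predicted to be continuous up to a single value of $\Delta$ and discontinuous beyond it.

Ellis, Otto and Touchette [11] proved this on the complete graph, where the tricritical point is $(\Delta,\beta)=(\log4,3)$. Their parameters $\beta$ and $2\beta K$ are our $\Delta$ and $\beta$. Their proof reduces the model to a scalar equation and exploits a change in the concavity of that equation at $\Delta=\log 4$.

Much less is known on $\mathbb Z^d$. Gunaratnam, Krachun and Panagiotis [14], whose $\Delta$ has the opposite sign, proved for $d\ge3$ that the transition is continuous if $\Delta\le\log2$ and discontinuous if $\Delta$ is large. The first statement uses a mapping to an Ising ferromagnet together with [1], and this mapping is not ferromagnetic beyond $\log 2$. They left open whether the order of the transition changes only once, and they predicted that the tricritical point tends to the mean-field one as $d\to\infty$.

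Other methods do not decide this question. The infrared-bound method of Biskup and Chayes [5, 6] detects a jump when a mean-field free-energy barrier exceeds an error of order $1/d$, but the barrier vanishes at the tricritical point. Bauerschmidt, Lohmann and Slade [4] constructed a point with Gaussian decay of correlations for the weakly coupled $|\varphi|^6$ model on $\mathbb Z^3$; they note that their result does not show that first-order and second-order lines meet there. The recent sharpness theorems [15, 17] concern $\beta\ne\beta_c$.

In this paper we prove uniqueness of the tricritical point for all large $d$, confirm the prediction of [14], and find the magnetization exponents. For the Ising model, the exponents $1/2$ and $1/3$ are due to Aizenman and Fernández [2]. Our threshold dimension is very large and we do not compute it. Low dimensions remain open.

The proof has two main ingredients. The first is an exact representation of the parallel heat-bath dynamics by smooth random maps. The second is the observation that the martingale decomposition of this dynamics is a contraction, which expresses the random trajectory as a smooth function of its mean. The mean therefore solves a closed equation with rapidly decaying memory. Such an equation, and the bootstrap used to control it, are in the spirit of the lace expansion [9, 19]. Here the equation is nonlinear, and its derivation needs neither diagrammatic bounds nor the GHS inequality.

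Section 2 states the theorems. Section 3 derives the closed equation, and Section 4 analyzes it. Section 5 obtains the equation of state and treats the continuous transition. Section 6 treats the discontinuous transition.

**2. Statement of the theorems.** Write $\mu=(\beta,\Delta,h)$. For $h\ge0$, let $\langle\cdot\rangle$ be the infinite-volume plus state, and define

$$m(\mu)=\langle\sigma(0)\rangle,\qquad e(\mu)=\tfrac12\langle\sigma(0)J\sigma(0)\rangle,\qquad \beta_c(\Delta)=\inf\{\beta:m(\beta,\Delta,0)>0\}.$$

THEOREM 2.1. *There is $d_0$ such that for each $d\ge d_0$ there exists $\Delta_{\rm tri}$ with the following properties:*

(a) *If $\Delta\le\Delta_{\rm tri}$, then $m(\beta_c(\Delta),\Delta,0)=0$.*

(b) *If $\Delta>\Delta_{\rm tri}$, then $m(\beta_c(\Delta),\Delta,0)>0$.*

(c) *$\Delta_{\rm tri}=\log4+O(d^{-0.9})$ and $\beta_c(\Delta_{\rm tri})=3+O(d^{-0.9})$.*

THEOREM 2.2. *Let $d\ge d_0$. The following hold as $\ell\downarrow0$ and $h\downarrow0$, with positive constants $C,C'$ depending on $d$ and $\Delta$:*

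(a) *If $\Delta<\Delta_{\rm tri}$, then $m(\beta_c+\ell,\Delta,0)\sim C\ell^{1/2}$ and $m(\beta_c,\Delta,h)\sim C'h^{1/3}$.*

(b) *If $\Delta=\Delta_{\rm tri}$, then $m(\beta_c+\ell,\Delta,0)\sim C\ell^{1/4}$ and $m(\beta_c,\Delta,h)\sim C'h^{1/5}$.*

*Moreover, as $\Delta\downarrow\Delta_{\rm tri}$, the jump $m(\beta_c(\Delta),\Delta,0)$ lies between two positive multiples of $(\Delta-\Delta_{\rm tri})^{1/2}$.*

We use the following standard facts. The magnetization is nondecreasing and right-continuous in $\beta$ and in $h\geq 0$. The pressure $\Pi$ is convex, and its partial derivatives in $h$ and $\beta$ equal $m$ and $e$ wherever they exist. Hence, for fixed $\Delta$,

$$\int_{\beta_1}^{\beta_2}[e(\beta,h_1)-e(\beta,0)]\,d\beta=\int_0^{h_1}[m(\beta_2,h)-m(\beta_1,h)]\,dh\le h_1m(\beta_2,h_1).\tag{2.1}$$

Gaussian domination [12] gives, for finitely supported $f$,

$$\langle e^{(f,\sigma-m)}\rangle\le\exp\big[(f,(1-J)^{-1}f)/2\beta\big].\tag{2.2}$$

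On a torus this holds when $\sum f=0$. It passes to the plus state by approaching $h$ from above through fields with a unique Gibbs state. The ergodic theorem then removes the condition $\sum f=0$.

The numbers $j_n=\max_xJ^n(x)$ are nonincreasing, and $j_{2n}=\|J^n\|_2^2\le\min\{(n/d)^n,(Cd/n)^{d/2}\}$; for the second bound see [16, Appendix A]. For large $d$, these bounds and a direct count for $J^2$ and $J^3$ give

$$\sum_{i\ge n}j_i\le Cd^{-10}n^{-1000}\quad(n\ge50),\qquad \sum_{i\ge2}J^i(x)\le Cd^{-1}1_{x=0}+Cd^{-2}.\tag{2.3}$$

Throughout, $|x|$ is the $\ell^1$ norm and $\varepsilon=d^{-0.9}$. Constants $C,c$ do not depend on $d$, $\mu$, time or initial data, and $o(1)$ refers to $d\to\infty$. We fix $N=2\cdot10^5$ and $r_0=200$. The remaining constants are chosen in the order

$$c_0\ \text{(small)},\qquad Q,\qquad M,B,c_1,\qquad a,\qquad T_1,\qquad d_0 .$$

A constant is called *absolute* if it does not depend on these choices.

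**3. A closed equation for the mean of the dynamics.** In Sections 3–5, $\mu$ lies in a neighborhood of $\{\frac12\le\beta\le5,\ \Delta\le2,\ |h|\le1\}$. Define

$$p(\sigma|w)=\frac{e^{-\Delta\sigma^2+w\sigma}}{1+2e^{-\Delta}\cosh w},\qquad g(w)=\sum_\sigma\sigma p(\sigma|w),\qquad G(w)=\beta g(w)+h,$$

and put $s_\Delta=g'(0)=2/(2+e^\Delta)$. The mean-field equation of [11] is $w=G(w)$.

In the parallel heat-bath chain, the spins $\sigma_{t+1}(x)$ are independent given $\sigma_t$, with laws $p(\cdot|\beta J\sigma_t(x)+h)$. Suppose that $\sigma_0$ has the plus state as its law. Since $\mathbb Z^d$ is bipartite, the restriction of each $\sigma_t$ to either sublattice then has the corresponding marginal of that state.

3.1. *A smooth representation.* Let $\gamma^2$ be the exit time of Brownian motion from $(-\frac1{10},\frac1{10})$. Both $\gamma^2$ and $\gamma^{-2}$ have a finite exponential moment. A centered Gaussian variable $V$ with random variance $\gamma^2$ is distributed as the real part of the exit point of planar Brownian motion from the strip $|\mathrm{Im}\,w|<\frac1{10}$. Therefore

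$$\mathbb E\tilde F(w+V)=F(w),\qquad\text{where }\tilde F(w)=\mathrm{Re}\,F(w+i/10),\tag{3.1}$$

whenever $F$ is real on $\mathbb R$, analytic on the closed strip, and of at most linear growth there.

On the line $\mathrm{Im}\,w=\frac1{10}$, every term in the numerator and denominator of $p$ has argument at most $\frac1{10}$ in modulus. Thus $\tilde p(\cdot|w)$ is a probability vector comparable to $p(\cdot|w)$, and each derivative of $\tilde p(\sigma|w)$ in $(w,\Delta)$ is $O(\tilde p(\sigma|w))$. The identity $\partial_wp(1)=p(1)[p(0)+2p(-1)]$ and its mirror image show that $\tilde p$ is stochastically increasing in $w$.

Take independent copies $\gamma_z$ of $\gamma$ and independent standard normal variables $n_x$ and $n_{xz}$. Put $\Gamma_x=1/(J\gamma^{-2})(x)$ and

$$V(z)=\frac{\gamma_z}{\sqrt{2d}}\sum_{x\sim z}n_{xz},\qquad Y^0(x)=\frac{\Gamma_x}{\sqrt{2d}}\sum_{z\sim x}\frac{n_{xz}}{\gamma_z}.$$

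Let $Y^1$ be an independent copy of $Y^0$ given $\gamma$. With $\rho=\beta/10$, set

$$Y=\rho Y^0+\sqrt{1-\rho^2}\,Y^1,\qquad \xi=V-\rho JY .$$

Given $\gamma$, the variables $Y(x)$ are independent with variances $\Gamma_x$, and $\mathrm{Cov}(V(z),Y(x))=\rho J(z-x)\Gamma_x$. Hence $\xi$ is conditionally independent of $Y$, and its conditional covariance is at most $\mathrm{diag}(\gamma^2)$.

Let $\mathcal N$ be the standard normal distribution function. For $\theta\in\mathbb R^{\mathbb Z^d}$, let $f(x)$ be the quantile of level $\mathcal N(n_x)$ of the convolution of $\tilde p(\cdot|\theta(x))$ with the centered Gaussian law of variance $\Gamma_x/100$. Writing $\omega$ for all the random variables, define

$$\Theta(\theta,\omega)=\beta Jf+h+\xi .$$

The law of this map is invariant under the lattice symmetries and under simultaneous reversal of $\theta$, $h$ and $\Theta$.

For a random field $Z$, put $|Z|_q=\sup_x\|Z(x)\|_{L^q}$. For a random map $\Psi$ of fields and of $\mu$, let $\|D^n\Psi\|_q$ be the supremum of $|D^n\Psi[v_1,\dots,v_n]|_q$ over deterministic inputs and over directions $v_i$, in the fields and in $\mu$, with sup norm at most 1. We omit $q$ if $\Psi$ is deterministic.

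LEMMA 3.1. (a) *$\Theta$ is increasing in $\theta$. Given $\gamma$, the field $\Theta(\theta)$ has the law of $\beta J\sigma+h+V$, where the $\sigma(x)$ are independent of each other and of $V$, with laws $\tilde p(\cdot|\theta(x))$.*

(b) *There are absolute constants such that $\|D^n\Theta\|_q\le C$ for $1\le n\le N$ and $q\le cd$.*

(c) *$|\partial f(x)/\partial n_x|\le Ce^{C/\Gamma_x}\sqrt{\Gamma_x}\,(1+|n_x|)$.*

PROOF. Given $\gamma$, the pair $(f,\xi)$ has the law of $(\sigma+Y/10,\xi)$. Together with the monotonicity of $\tilde p$, this proves (a).

Let $\varphi$ be the Gaussian density of variance $u=\Gamma_x/100$, and let $\partial$ denote differentiation in $\theta(x)$ or $\Delta$. Implicit differentiation shows that $\partial f(x)$ is the value at $y=f(x)$ of

$$\frac{\sum_{i=0,1}\partial\tilde p(\sigma\ge i)\int_{i-1}^i\varphi(y-t)\,dt}{\sum_\sigma\tilde p(\sigma)\varphi(y-\sigma)} .$$

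Every derivative of $\tilde p(\sigma\ge i)$ is at most $C\min\{\tilde p(\sigma\ge i),\tilde p(\sigma<i)\}$. For $t\in[i-1,i]$ we have $\varphi(y-t)\le e^{1/2u}\varphi(y-\sigma)$, for all $\sigma\ge i$ if $y\ge0$ and for all $\sigma<i$ if $y\le0$. After cancelling $e^{-y^2/2u}$, we see that the quotient and its derivatives in $(y,\theta,\Delta)$ are bounded by $Ce^{C/\Gamma_x}$. The same then holds for the derivatives of $f(x)$.

Now $1/\Gamma_x$ is an average of $2d$ independent variables with an exponential moment, and so is $J\gamma^2(x)\ge\Gamma_x$. Thus $e^{C/\Gamma_x}$ and $\Gamma_x$ are bounded in $L^q$ for $q\le cd$. Derivatives in $\beta$ produce only the additional terms $Jf$, $JY^0$ and $JY^1$, and $|JY^i|_q\le C\sqrt{q/d}$. This proves (b).

For (c), suppose by symmetry that $n_x\le0$, so that $f(x)\le1$. On $(-\infty,1]$, the density of the convolution is at least $cu^{-1/2}e^{-2/u}$ times its distribution function. Also $\mathcal N'(n_x)\le C(1+|n_x|)\mathcal N(n_x)$. Part (c) follows. □

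Let $\theta_t=\Theta(\theta_{t-1},\omega_t)$ with independent $\omega_t$. By (3.1), if $\theta_0=\beta J\sigma_0+h+V_0$, then $(\theta_t)$ has the law of $(\beta J\sigma_t+h+V_t)$, where $(\sigma_t)$ is the heat-bath chain. Define

$$\Phi_r(\theta)=\mathbb E[\theta_r\mid\theta_0=\theta],\qquad\Xi_r(\theta,\omega)=\Phi_r(\Theta(\theta,\omega))-\Phi_{r+1}(\theta).$$

Then $\Phi_1=J\tilde G$, and the martingale decomposition of $\theta_t$ reads

$$\theta_t=\Phi_t(\theta_0)+\sum_{r=0}^{t-1}\Xi_r(\theta_{t-r-1},\omega_{t-r}).\tag{3.2}$$

Since $\partial f/\partial\theta\ge0$ has conditional mean $\tilde g'(\theta)$, we also have

$$0\le\partial\Phi_r(\theta)(0)/\partial\theta(z)\le C^rJ^r(z).\tag{3.3}$$

3.2. *The martingale increments.* We repeatedly use two devices. Put $q_0=c_0d$ and $v(r)=\#\{x:|x|\le r\}^{N/q_0}$. Then $v(r)\le(2r+1)^{N/c_0}$, and $v(r)\to1$ for fixed $r$ as $d\to\infty$.

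*Random arguments.* Let $L$ be a random multilinear map of range $r$ whose conditional $L^q$ norm, given random fields $Z_i$, is at most $\alpha$. Let $n=\sum n_i\le N$ and $q\le q_0/n$. Bounding each $Z_i$ by its maximum over a ball and applying Hölder's inequality gives

$$|L[Z_1,\dots,Z_k]|_q\le\alpha\,v(r)\prod_i|Z_i|_{q_0/n_i}.\tag{3.4}$$

*Interpolation.* Suppose that $\|\Psi\|_q\le\alpha$ and $\|D^{n'}\Psi\|_q\le\alpha'$, where $\alpha\le\alpha'$. The Landau–Kolmogorov inequality along lines, followed by polarization, gives

$$\|D^n\Psi\|_q\le C\alpha^{1-n/n'}(\alpha')^{n/n'}\qquad(n\le n').\tag{3.5}$$

We say that $(H_t)$ holds at $\mu$ if, for all $\theta$, $u$ and $1\le r\le t$,

$$\|D\Phi_r(\theta)u\|_\infty\le Mr^B\|u\|_\infty,\qquad\text{and}\qquad\|D\Phi_r(\theta)u\|_\infty\le d^{-20}r^{-a}\|u\|_2\quad\text{if }r\ge r_0 .$$

For $r<r_0$, put $\chi_r=1$. For $r\ge r_0$, put $\varrho_r=c_1r^{-5}$ and consider the set of $\mu$ such that $(H_r)$ holds throughout the ball of radius $2\varrho_r$ about $\mu$. Let $\chi_r$ be the indicator of this set, mollified at scale $\varrho_r$. Then $(H_r)$ holds on the support of $\chi_r$, and $\chi_r(\mu)=1$ if $(H_r)$ holds within distance $3\varrho_r$ of $\mu$. The derivatives of $\chi_r$ up to order $N$ are at most $Cr^C$.

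Define $k_q(r)=C_0(q/d)^{0.49}$ for $r<r_0$ and $k_q(r)=d^{-10}r^{-0.98a}$ for $r\ge r_0$, and write $k=k_{q_0}$. Here $C_0$ is an absolute constant supplied by the next proof. We choose $c_0$ so small that $\sum_rk(r)\le\frac12$ and that Lemma 3.1(b) applies with $q=Nq_0$.

LEMMA 3.2. *For $2\le q\le q_0$, $0\le n\le1000$ and $(n,r)\ne(0,0)$,*

$$v(r+1)\,\|D^n(\chi_r\Xi_r)\|_q\le k_q(r).$$

*In addition, $\|\Xi_0\|_q\le Cd$, and $\|\Xi_r\|_q\le C\sqrt{q/d}$ for $1\le r<r_0$.*

PROOF. First let $1\le r<r_0$. By (3.3), $\Phi_r(\beta J\sigma+h+V)(0)$ is a function of the independent variables $\sigma(x)$ and $V(z)$ whose Lipschitz constants have maximum $O(1/d)$ and sum $O(1)$. These variables have exponential tails, so Bernstein's inequality for martingales gives $\|\Xi_r\|_q\le C\sqrt{q/d}$. The same bound holds for $\Xi_0-V=\beta J(f-\mathbb Ef)-\rho JY$. For $r<r_0$, the derivatives of $\Xi_r$ of orders 1 to $N$ are bounded by Lemma 3.1(b) and the chain rule. Now (3.5) gives the assertion for $r<r_0$.

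Next let $r\ge r_0$, assume $(H_r)$, and put $\delta=d^{-20}r^{-a}$. We use the Gaussian inequality $\|X-\mathbb EX\|_q\le C\sqrt q\,\||\nabla X|\|_q$ twice. First condition on $\gamma$ and apply it in the variables $n_x$ and $\xi$, using Lemma 3.1(c) and the bound on the covariance of $\xi$. This bounds the $L^q$ norm of the fluctuation around the conditional mean by $Cd^2v(r+1)\delta$.

By Lemma 3.1(a), the conditional mean is a $\delta$-Lipschitz function of $\gamma$ in $\ell^2$. The product formula for $\cosh$ represents $\gamma_z^2$ as a sum of squares of independent Gaussians with summable variances. Thus $\gamma_z$ is a Lipschitz function of a Gaussian sequence, and the second application yields

$$\|\Xi_r\|_{q_0}\le Cd^{-18}v(r+1)r^{-a}.\tag{3.6}$$

We claim that $(H_t)$ implies

$$\|D^n\theta_t\|_{q_0/n}\le Ct^C\qquad(1\le n\le N),\tag{3.7}$$

with constants independent of $a$. Assume this at all earlier times $r$. It bounds the derivatives of $\Phi_r$, and hence those of $\Xi_r$, by $Cr^C$. Interpolation with (3.6) in the variable $\theta$ gives $v(r+1)\|D_\theta\Xi_r\|_{q_0}\le k(r)$ if $a$ is large. Differentiating (3.2) and using (3.4), we obtain

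$$\|D_\theta\theta_t\|_{q_0}\le Mt^B+\tfrac12\max_{r<t}\|D_\theta\theta_r\|_{q_0}\le2Mt^B.$$

Any other derivative $Z_j$ of $\theta_j$ satisfies $Z_{j+1}=D_\theta\Theta\,Z_j+S_j$, where $S_j$ involves only derivatives of $\Theta$ and lower derivatives of $\theta_j$. Variation of constants, the last display and (3.4) now prove (3.7) by induction on $n$.

On the support of $\chi_r$ we therefore have both (3.6) and $\|D^N(\chi_r\Xi_r)\|_{q_0}\le Cr^C$. A last application of (3.5) completes the proof. □

Let $\kappa(t)=(1+t)^{-0.98a}$. The $n$-fold convolution of $k$ is at most $Cn^{a+1}2^{-n}\kappa$. Consequently,

$$x_t\le y_t+\sum_{r<t}k(r)x_{t-r-1}\ \text{ for all }t\qquad\text{implies}\qquad x\le C\,\kappa*y .\tag{3.8}$$

We also note that $\kappa*\kappa\le C\kappa$.

3.3. *The trajectory as a function of its mean.* We now replace the means in (3.2) by arbitrary fields $w_0,w_1,\dots$ and define recursively

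$$\theta_t=w_t+\sum_{r<t}\chi_r(\mu)\,\Xi_r(\theta_{t-r-1},\omega_{t-r}).\tag{3.9}$$

Let $F$ be either $G$ or the function $E(w)=wg(w)$. Put $F_t(w_0,\dots,w_t)=\mathbb E\tilde F(\theta_t)$, and

$$R_1^F=F_1(w_0,w_1)-F(w_1),\qquad R^F_r=F_r(w_0,\dots,w_r)-F_{r-1}(w_1,\dots,w_r)\quad(r\ge2).$$

We write $R_r=R_r^G$. If $\chi_r(\mu)=1$ for $r<t$ and $w_s=\Phi_s(\theta_0)$, then (3.9) coincides with (3.2). In that case the mean solves the closed equation

$$w_{t+1}=J\Big[G(w_t)+\sum_{r=1}^tR_r(w_{t-r},\dots,w_t)\Big],\qquad t\ge1 .\tag{3.10}$$

The bracket at $x$ involves $w_{t-j}(y)$ only if some nearest-neighbor walk of $j$ steps joins $x$ to $y$.

For $h=0$, extend the sum in (3.10) to all $r\ge1$ and write its derivative at zero input as $\sum_{j\ge1}K_ju_{t+1-j}$. Each $K_j$ is a symmetric convolution kernel. Let $\hat K_j$ be its sum, and put $E_j=K_j-\hat K_jJ^j$.

PROPOSITION 3.3. *Let $\varepsilon_r=\max_F\max_{n\le10}\|D^nR_r^F\|$. Then*

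$$\sum_rr^{1.9a}\varepsilon_r\le\varepsilon,\qquad\sum_jj^{1.9a}\|E_j\|_1\le d^{-1.4}.$$

PROOF. *Step 1: bounded derivatives.* Differentiate (3.9) $n$ times. By Lemma 3.2 and (3.4), the terms containing an $n$th derivative of an earlier $\theta_s$ have total coefficient at most $\frac12$. Induction on $n$ gives $\|D^n\theta_t\|_{q_0/n}\le C$. Hence $\|D^nF_t\|\le C$ for $1\le n\le1000$, uniformly in $t$.

*Step 2: smallness.* Let $X$ be the value at 0 of the right side of (3.9) without the term $r=0$. It is determined at time $t-1$, has mean $w_t(0)$, and satisfies $\|X-w_t(0)\|_4\le Cd^{-1/2}$. By (3.1),

$$F_t(0)=\mathbb E[F(X)+\Psi(X,\theta_{t-1})],\qquad\Psi(y,\theta)=\mathbb EF\big(y+\beta J(\sigma-\mathbb E\sigma)(0)\big)-F(y),$$

with $\sigma$ as in Lemma 3.1(a). Taylor's formula gives $|\Psi|+|\partial_y\Psi|\le C/d$ and $|\partial\Psi/\partial\theta(z)|\le C/d^2$ for $z\sim0$. Thus $\|R^F_r\|\le C/d$ for all $r$.

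Now take $F=G$, $h=0$ and zero input, and differentiate in a direction $u$ with sup norm 1. The derivatives of $X$ and $\theta_{t-1}(z)$ equal $u_t(0)$ and $u_{t-1}(z)$, up to centered errors of $L^2$ norm $O(d^{-0.49})$. Since $G''(0)=0$, we have $\|G'(X)-G'(0)\|_2\le C/d$. By lattice symmetry, the derivative of $G_t$ is therefore a linear combination of $u_t$ and $Ju_{t-1}$, up to an error $O(d^{-1.49})$. It follows that

$$\|E_j\|_1\le Cd^{-1.49}.\tag{3.11}$$

*Step 3: decay of the memory.* Let $r_*=\max(r_0,t^{0.99})$. Multiply the terms with $r>r_*$ in (3.9) by $\lambda\in[0,1]$. For $\lambda=0$, Lemma 3.2 shows that the solutions started at times 0 and 1 differ at time $t$ by at most $Cd\,2^{-t/(r_*+1)}$ in $L^{q_0}$. It remains to bound $\partial_\lambda F_t$.

We have $\partial_\lambda\theta_t=\sum_{s\le t}\sum_{r_*<r<s}Z_t^{s,r}$. Here $Z=Z^{s,r}$ vanishes before time $s$, equals $\chi_r\Xi_r(\theta_{s-r-1},\omega_{s-r})$ at time $s$, and afterwards solves the homogeneous linearization of (3.9) along $\theta$. By (3.8), $|Z_j|_{q_0}\le Ck(r)\kappa(j-s)$.

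Let $\theta^*$ be the solution in which $\omega_{s-r}$ is replaced by an independent copy. Again by (3.8), $|\theta_j-\theta_j^*|_{q_0}\le Cd\,\kappa(r)$ for $j\ge s$. Let $Z^*$ have the same value as $Z$ at time $s$ but evolve along $\theta^*$. The second-derivative bound in Lemma 3.2 and (3.8) give

$$|Z_t-Z_t^*|_{q_0/2}\le Cd\,\kappa(r)k(r)\kappa(t-s).$$

On the other hand, $\tilde F'(\theta_t^*)Z_t^*$ is a linear function of $\Xi_r(\theta_{s-r-1},\omega_{s-r})$ whose coefficients do not involve $\omega_{s-r}$. Its expectation is therefore zero. Hence $|\partial_\lambda F_t|\le Cd\sum_{r>r_*}\kappa(r)k(r)$. The same bound holds for the solution started at time 1, so

$$\|R_t^F\|\le Cd\exp(-ct^{0.01})+Cd^{-9}t^{-1.93a}.$$

*Step 4.* Combine the last bound with $\|R_t^F\|\le C/d$ and interpolate with Step 1. This raises the bounds to the power $0.99$, and the first assertion follows. The second follows from (3.11) and the bound $\|E_j\|_1\le2\sum_{r\ge j-1}\varepsilon_r$, with $\varepsilon_r$ estimated from Step 3. □

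3.4. *The Landau coefficients.* For real $w$, define

$$\bar F(w;\mu)=F(w)+\sum_{r\ge1}R_r^F(w,\dots,w).$$

This function is within $\varepsilon$ of $F$ in $C^{10}$, jointly in $w$ and $\mu$. At $h=0$, $\bar G$ is odd and $\bar E$ is even.

The equation $\partial_w\bar G(0;\beta,\Delta,0)=1$ has a unique solution $\beta_0(\Delta)=1/s_\Delta+O(\varepsilon)$. Put $\mu_0=(\beta_0(\Delta),\Delta,0)$ and $\ell=\beta-\beta_0(\Delta)$, and write

$$\bar G(w;\mu_0)=w-bw^3-\alpha_5w^5+O(w^7).$$

Then $b(\Delta)=(3s_\Delta-1)/6+O(\varepsilon)$ in $C^1$. Hence $b$ has exactly one zero, and this zero is simple. We define $\Delta_{\rm tri}$ to be this zero. It satisfies

$$\Delta_{\rm tri}=\log4+O(\varepsilon),\qquad\beta_0(\Delta_{\rm tri})=3+O(\varepsilon),\qquad\alpha_5(\Delta_{\rm tri})=\tfrac1{180}+O(\varepsilon).\tag{3.12}$$

For $T\ge1$, let $A_T>0$ solve $b_+A_T^2+A_T^4=1/T$, and define

$$\mathcal W_T=\{\mu:\ |\ell|\le1/T,\quad b\ge-T^{-1/2},\quad|h|\le A_T/T\}.$$

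Put $U(w)=w-\bar G(w;\mu)$. There is an absolute $T_0$ such that, for $T\ge T_0$, $\mu\in\mathcal W_T$ and $|w|\le10$, the function $\bar G$ is increasing and

$$\begin{gathered}\operatorname{sgn}(w)\,U(w)\ge c|w|(b_+w^2+w^4)-C(|w|+A_T)/T,\\ |U'(w)|\le C(b_+w^2+w^4+1/T),\qquad|U(0)|\le CA_T/T .\end{gathered}\tag{3.13}$$

The constants here are absolute. Indeed, $g$ is strictly concave on $(0,\infty)$ when $\frac13\le s_\Delta\le1$, by the computation in [11, Theorem 3.5]. Compactness and (3.12) then give $w-\bar G(w;\mu_0)\ge c(b_+w^3+w^5)-b_-w^3$ on $[0,10]$. The term containing $b_-$ is absorbed by Young's inequality. Finally, $\bar G(w;\mu)-\bar G(w;\mu_0)=O(|\ell w|+|h|)$.

**4. Analysis of the closed equation.** So far we do not know that the cutoffs $\chi_r$ ever equal 1. Let $T(t)>T_0$ solve $t=Q(T-T_0)\log T$. The main result of this section is the following.

THEOREM 4.1. *For each $t\ge1$ and $\mu\in\mathcal W_{T(t)}$, condition $(H_t)$ holds and $\chi_r(\mu)=1$ for $r<t$.*

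The proof is given in Section 4.4. Until then we fix $T\ge T_0$ and $\mu\in\mathcal W_T$, and we consider only times $t\le QT\log T$ up to which (3.10) is valid. We put $\nu_t=1/\min(t,T)$.

4.1. *The linear part.* A positive function $W_t(x)$ is called a *weight* if $JW_t^2\le W_{t+1}^2$ and

$$W_{t'}(x')\le C_ar^{1.8a}W_t(x)\qquad\text{whenever }r\ge\max(1,|x-x'|+|t-t'|).\tag{4.1}$$

The constant 1 is a weight. Write $\|u\|_t=\sup_x|u(x)|/W_t(x)$. A kernel acting over $j$ time steps is measured by its operator norm from $\|\cdot\|_t$ to $\|\cdot\|_{t+j}$, uniformly in $t$.

Let $\tau_x$ denote translation and $\zeta$ the delay by one time step. For a sequence of fields, $\nabla u_t$ denotes any of the differences $\tau_eu_t-u_{t-1}$ with $|e|=1$. Take the kernels $K_j$ at $\mu_0$, and define the formal series $K=\sum K_j\zeta^j$ and $H=(1-K)^{-1}=\sum H_t\zeta^t$.

LEMMA 4.2. *For every weight, $\|H_t\|\le2$ and $\|\nabla H_t\|\le C\sqrt{d/(t+1)}$.*

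PROOF. We start with the reverse Poincaré argument [3]. Put $\mathrm{Var}(u)=Ju^2-(Ju)^2$. Jensen's inequality gives $\mathrm{Var}(Ju)\le J\,\mathrm{Var}(u)$, and so

$$J^nu^2\ge\sum_{i<n}J^{n-1-i}\mathrm{Var}(J^iu)\ge n\,\mathrm{Var}(J^{n-1}u).$$

For $\partial=\tau_e-\tau_{e'}$ we have $(\partial u)^2\le4d\,\mathrm{Var}(u)$. Therefore

$$\|J\|\le1,\qquad\|\partial J^{n-1}\|\le2\sqrt{d/n}.\tag{4.2}$$

Since $\sum\hat K_j=1$, we can write $1-\sum\hat K_jy^j=(1-y)P(y)$. Both $P$ and $1/P$ equal $1+O(\varepsilon)$ in the algebra of power series summable against $(1+j)^{1.85a}$. With $E'=\sum_j E'_j\zeta^j=P(\zeta J)^{-1}\sum_j E_j\zeta^j$, we obtain

$$H=P(\zeta J)^{-1}\sum_{n\ge0}(E')^n(1-\zeta J)^{-n-1}.$$

Each $E_j'$ is an even kernel of sum zero, supported on sites $|x|\le j$ with the parity of $j$. The identity

$$\tau_x+\tau_{-x}-\tau_{x'}-\tau_{-x'}=(\tau_x-\tau_{x'})(1-\tau_{-x-x'})$$

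expresses $E_j'$ as a combination of operators $\tau_y\partial\partial'$ with $|y|\le Cj$ and total coefficient at most $Cj^2\|E_j'\|_1$.

The coefficient of $\zeta^t$ in the $n$th term of the series is

$$\sum_{j_1+\dots+j_n+i=t}\binom{i+n}{n}E'_{j_1}\cdots E'_{j_n}J^i .$$

All these operators commute. Split $J^i$ into $2n+1$ nearly equal powers, and give two of them to each $E'_j$. By (4.1) and (4.2), each $E_j'$ then contributes at most

$$Cj^{1.8a+2}\|E_j'\|_1\,\frac{d(n+1)}{i+n+1}.$$

The $n$ fractions cancel the binomial coefficient up to a factor $C^n$. By Proposition 3.3, the $n$th term has norm at most $(Cd^{-0.4})^n$. This proves the first bound.

For the second, write $\tau_e-\zeta=\tau_e(1-\zeta J)+\zeta(\tau_eJ-1)$. For $n\geq 1$, the first summand multiplies the binomial coefficient by $n/(i+n)$; for $n=0$ it leaves only the term $i=0$. The second summand is an average of translated operators $\partial$, and we give it the remaining power of $J$. Since $t+1\le(i+1)\prod(1+j_l)$, the bound follows. □

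4.2. *The mean trajectory.* From now on, $K$ acts on sequences restricted to positive times.

LEMMA 4.3. *For every $\theta_0$, the fields $w_t=\Phi_t(\theta_0)$ satisfy*

$$|w_t|\le CA_{1/\nu_t}\le C\nu_t^{1/4},\qquad|\nabla w_{t+1}|\le C\sqrt d\,\nu_t^{3/4},\qquad|w_{t+1}-Jw_t|\le C\nu_t^{3/4}$$

*for $t\ge1$. The first constant is absolute.*

PROOF. By monotonicity and locality, it suffices to prove the first bound for constant $\theta_0$. Then $w_t$ is a number with $|w_t|\le7$. By (3.10), the increments $y_t=w_{t+1}-w_t$ satisfy

$$|y_t+U(w_t)|\le\sum_{r<t}\varepsilon_r\sum_{j=1}^r|y_{t-j}|+C\varepsilon t^{-10}.\tag{4.3}$$

Let $\bar w_t$ solve $b_+\bar w_t^2+\bar w_t^4=C_*\nu_t$, where $C_*$ is a large absolute constant. Then $\bar w_1\geq 7$, $\bar w_{t+1}\ge(1-\nu_t)\bar w_t$, and $\nu_s\bar w_s\le(1+t-s)^2\nu_t\bar w_t$ for $s\le t$.

Suppose that $|w_s|\le\bar w_s$ for $1\le s\le t$. By (3.13), (4.3) and induction, $|y_s|\le CC_*\nu_s\bar w_s$ for these $s$. The right side of (4.3) is therefore $o(1)\nu_t\bar w_t$. If $\bar w_{t+1}\ge7$, there is nothing to prove. Otherwise $\bar w_t\le10$, and (3.13) and the monotonicity of $\bar G$ give

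$$|w_{t+1}|\le\bar w_t\,[1-(cC_*-C-o(1))\nu_t]\le\bar w_{t+1}.$$

This proves the first bound. For arbitrary $\theta_0$, it implies

$$|U(w_t)|\le C\nu_t^{5/4},\qquad|U'(w_t)|\le C\nu_t.\tag{4.4}$$

Put $S_r=R_r(\cdot\,;\mu)-DR_r(0;\mu_0)$. The map $R_r(\cdot\,;\mu_0)$ is odd. Hence, on inputs bounded by $\alpha$, the derivatives in the fields satisfy

$$\|DS_r\|\le C\varepsilon_r(\alpha^2+1/T),\qquad\|D^2S_r\|\le C\varepsilon_r(\alpha+1/T).\tag{4.5}$$

In $S_r(w_{t-r},\dots,w_t)(x)$, replace every input by the constant $w_t(x)$. Each input changes by a sum of at most $r$ differences $\nabla w_s$. After the replacement, the nonlinear terms in (3.10) add up to $-U(w_t(x))$, apart from the terms $r\ge t$. Thus

$$|w_{t+1}-(Kw)_{t+1}|\le C\nu_t^{5/4}+C\nu_t^{1/2}\sum_{r<t}\varepsilon_rr^2\max_{t-r<s\le t}\|\nabla w_s\|_\infty.\tag{4.6}$$

Assume that $|\nabla w_s|\le C_2\sqrt d\,\nu_s^{3/4}$ for $2\le s<t$. Define $v_s=(1-2\nu_t(t-s))_+w_s$. Then $((1-K)v)_s$ vanishes for $s\le t-1/(2\nu_t)$. For the remaining $s\le t$, (4.6) bounds it by $C(1+C_2\varepsilon\sqrt d)\nu_t^{5/4}$. Lemma 4.2 gives

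$$|\nabla w_t|\le C(1+C_2\varepsilon\sqrt d)\sqrt d\,\nu_t^{3/4}.$$

Since $\varepsilon\sqrt d=o(1)$, the induction closes for large $C_2$.

Finally, freezing the inputs of $R_r$ in (3.10) shows that $w_{t+1}-Jw_t=-JU(w_t)+O(\varepsilon\sqrt d\,\nu_t^{3/4})$. This gives the third bound. □

4.3. *Differences of trajectories.* Let $w_t$ and $w_t'$ be two mean trajectories, and put $u_t=w_t-w_t'$. For the first-order transition we will need the additional conditions

$$h=0,\qquad|b|\le T^{-1/2},\qquad-1/T\le\ell\le-l_0/2T,\qquad T\ge T_1,\tag{4.7}$$

where $l_0>0$ is an absolute constant fixed in Section 6.3.

LEMMA 4.4. *There are absolute constants $M_0,B_0,\eta>0$ with the following properties:*

(a) *For every weight, $\|u_t\|_t\le M_0t^{B_0}e^{B_0t/T}\|u_0\|_0$.*

(b) *Assume* (4.7). *If $|w_s(y)|$ and $|w_s'(y)|$ are at most $\eta T^{-1/4}$ whenever $T\le s\le t$ and $|y-x|\le t-s$, then $|u_t(x)|\le M_0t^{B_0}e^{-\eta t/T}\|u_0\|_\infty$.*

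PROOF. Every convex combination $w^\lambda$ of $w$ and $w'$ obeys the bounds of Lemma 4.3. Write $S_r(w)-S_r(w')=\int_0^1DS_r(w^\lambda)u\,d\lambda$, and freeze both $w^\lambda$ and $u$ as in the preceding proof. This gives the linear equation

$$u_{t+1}-(Ku)_{t+1}=-J(\Upsilon_tu_t)+\rho_t,\qquad\Upsilon_t=\int_0^1U'(w_t^\lambda)\,d\lambda.\tag{4.8}$$

As in (4.4), $|\Upsilon_t|\le C\nu_t$ with an absolute constant. By (4.1), (4.5) and Lemma 4.3,

$$\|\rho_t\|_{t+1}\le C\sum_{r<t}\varepsilon_rr^{1.8a+3}\max_{t-r<s\le t}\big(\nu_t^{1/2}\|\nabla u_s\|_s+\sqrt d\,\nu_t\|u_s\|_s\big)+C\varepsilon t^{-0.1a}\max_{0\le s\le t}\|u_s\|_s .$$

Let $\Omega_t=M_0t^{4C_1}e^{\Lambda t}\|u_0\|_0$, where $\Lambda=8C_1/T$ and $C_1$ is a large absolute constant. We prove by induction that

$$\|u_s\|_s\le\Omega_s,\qquad\|\nabla u_s\|_s\le C_2\sqrt{d\nu_s}\,\Omega_s.\tag{4.9}$$

If (4.9) holds up to time $s$, then $\|\rho_s\|_{s+1}\le C(1+C_2)\varepsilon\sqrt d\,\nu_s\Omega_s=o(1)\nu_s\Omega_s$. The right side of (4.8) at time $s$ thus has norm at most

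$$(C_1/s+\Lambda/4)\,\Omega_s\le\tfrac14(\Omega_{s+1}-\Omega_s).\tag{4.10}$$

Also $\|u_1\|_1\le C\|u_0\|_0$. Applying $H$ and Lemma 4.2, we get $\|u_t\|_t\le2\|u_1\|_1+\frac12\Omega_t\le\Omega_t$ and

$$\|\nabla u_t\|_t\le C\sqrt{d/t}\,\|u_1\|_1+C\sqrt d\sum_{s<t}(t-s)^{-1/2}\nu_s\Omega_s\le C\sqrt{d\nu_t}\,\Omega_t .$$

The last constant does not depend on $C_2$. This closes the induction and proves (a).

For (b), use the weight 1 and put $\alpha=U'(0)$, which lies between $cl_0/T$ and $C/T$. If $\eta$ is small, then $|\Upsilon_s-\alpha|\le\alpha/100$ for $s\ge T$ in the backward cone of $(t,x)$. We may replace $\Upsilon$ by $\alpha$ outside this cone in the linear equation (4.8), since that does not change $u_t(x)$.

The sequence $v_s=e^{\alpha s}u_s$ satisfies

$$v_{s+1}-(Kv)_{s+1}=\sum_j(e^{\alpha j}-1)K_jv_{s+1-j}-e^\alpha J(\Upsilon_sv_s)+e^{\alpha(s+1)}\rho_s .$$

For $j\le QT\log T$ we have $e^{\alpha j}\le Cj^{CQ}$, and these factors are absorbed because $a$ is large. Assume (4.9) for $v$, now with $\Lambda=\alpha/2$. Then the right side equals $-J((\Upsilon_s-\alpha)v_s)$ up to an error $(o(1)+C/T)\nu_s\Omega_s$. Thus (4.10) holds again, and the same induction proves (b). □

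4.4. *Proof of Theorem 4.1.* We use induction on $t$. Let $\mu\in\mathcal W_{T(t)}$ and $r_0\le r<t$. Each of the three inequalities defining $\mathcal W_{T(r)}$ holds at $\mu$ with a margin of at least $cr^{-3}$. If $c_1$ is small, the ball of radius $3\varrho_r$ about $\mu$ therefore lies in $\mathcal W_{T(r)}$. By induction, $\chi_r(\mu)=1$. The preceding lemmas now apply up to time $t$, with $T=T(t)$.

Lemma 4.4(a) gives the first inequality in $(H_t)$, with $M=e^{B_0}M_0$ and $B=B_0(1+Q)$. For $r_0\le t\le\sqrt d$, the second follows from (3.3), because $C^t\|J^t\|_2\le d^{-t/5}$.

Let $t>\sqrt d$ and $s=\lceil t^{1/4}\rceil$. For $\|u\|_2=1$, put $S=s^2+i/2+\|x\|_2^2$ and

$$\phi_i(x)=(s^2/S)^{4a}+S^{-1.8a},\qquad W_i(x)^2=\sum_zu(z)^2\phi_i(x-z).$$

We check that $W$ is a weight. A step of simple random walk changes $S$ by an amount that is at most $1+2\sqrt S$ in modulus, has mean 1, and has second moment at most $1+4S/d$. For $p\le4a$ and large $d$, Taylor's formula gives $JS^{-p}\le S^{-p}(1-p/2S)\le(S+\frac12)^{-p}$. Hence $JW_i^2\le W_{i+1}^2$.

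Two space-time points at distance at most $r$ satisfy $S\le2S'+3r^2$. If $S'\ge r^2$, then $\phi'\le C\phi$. Otherwise $\phi\ge cr^{-3.6a}$ and $\phi'\le2$. This proves (4.1).

Let $Z$ be the derivative of $\theta_s$ in the direction $u$. Differentiating (3.2), and using $(H_s)$, locality and (3.8), we obtain

$$\|Z(y)\|_{q_0}\le C\kappa(s)\Big(\sum_{|z-y|\le s}u(z)^2\Big)^{1/2}\le C\kappa(s)W_0(y).$$

By the Markov property, $D\Phi_t(\theta)u=\mathbb E[D\Phi_{t-s}(\theta_s)Z]$. Lemma 4.4(a) and (3.4) now give

$$|D\Phi_t(\theta)u|\le Ct^Bv(t)\kappa(s)\sup_xW_{t-s}(x)\le Ct^{B+N/c_0-0.245a-0.9a}\le t^{-1.1a}.$$

Since $t>\sqrt d$, this is at most $d^{-20}t^{-a}$. □

**5. The equation of state and the continuous transition.** We now return to the plus state.

PROPOSITION 5.1. *Let $T\ge T_1$, $\mu\in\mathcal W_T$ and $h\ge0$. Then $w=\beta m+h$ satisfies $w\le CA_T$ with an absolute constant, and*

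$$|\bar G(w)-w|\le CT^{-1.65},\qquad|\bar E(w)-2\beta e-hm|\le CT^{-1.4}.$$

PROOF. Start the chain from the plus state, and let $t=\lceil T\rceil$. The random fields $w_s=\Phi_s(\theta_0)$ have mean $w$, so Lemma 4.3 gives $w\le CA_T$.

Put $j=\lceil T^{0.01}\rceil$. By Lemma 4.3,

$$w_t-w=\beta\,\mathbb E\big[J^{j+1}(\sigma_{t-j}-m)\mid\theta_0\big]+O(T^{-0.74}).\tag{5.1}$$

Jensen's inequality, (2.2) and (2.3) imply that $|w_t-w|_2\le CT^{-0.74}$.

By (3.1) and Theorem 4.1,

$$\langle F(\beta J\sigma(0)+h)\rangle=\mathbb E\Big[F(w_t)+\sum_{r\le t}R_r^F(w_{t-r},\dots,w_t)\Big](0).$$

The DLR equations show that the left side equals $w$ for $F=G$ and $2\beta e+hm$ for $F=E$. The terms with $r>T/2$, here and in $\bar F$, contribute $O(T^{-10})$. Expand the other terms about the constant $w$. The linear terms have mean zero.

By Lemma 4.3, the inputs of $R_r^F(0)$ differ from $w_t(0)$ by at most $CrT^{-1/4}\min(1,\sqrt{d/T})$. Since $\varepsilon\min(1,d/T)\le T^{-0.9}$, the quadratic remainders total $O(T^{-1.48}+T^{-1.4})$. For $F=G$, oddness at $h=0$ gives the second derivatives an extra factor $T^{-1/4}$. □

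Taylor expansion about $(0;\mu_0)$ turns the proposition into

$$(\alpha_0+O(T^{-1/4}))\,h+\alpha_1\ell w-bw^3-\alpha_5w^5=O(T^{-1.65}),\tag{5.2}$$

$$e=e_0(\beta,\Delta)+(\alpha_2+O(T^{-1/2}))\,w^2+O(T^{-5/4}).\tag{5.3}$$

Here $\alpha_0=1+o(1)$, $\alpha_1=s_\Delta+o(1)$ and $\alpha_2=s_\Delta^2/2+o(1)$ depend only on $\Delta$ and $d$.

PROOF OF THEOREM 2.1(a), (c) AND THEOREM 2.2(a), (b). Fix $d$ and $\Delta\le\Delta_{\rm tri}$; constants in this proof may depend on them. Since $b\ge0$, the point $\mu_0$ belongs to every $\mathcal W_T$. Therefore $m(\mu_0)=0$.

Let $\ell>0$ be small, and take $T=1/\ell$. Put $w_*=(\alpha_1\ell/b)^{1/2}$ if $b>0$ and $w_*=(\alpha_1\ell/\alpha_5)^{1/4}$ if $b=0$. In both cases $w_*$ is comparable to $A_T$. At $h=0$, equation (5.2) leaves two possibilities: $w\sim w_*$ or $w=O(\ell^{0.65})$.

Suppose that the second holds. By monotonicity, it holds throughout the interval $[\beta_0+\ell/2,\beta_0+\ell]$. At the field $h_1=\ell^{1.6}$, the term $\alpha_0h_1$ exceeds the error in (5.2). Since $w\ge0$, this forces $w\ge cw_*$ throughout the same interval. Now (2.1) and (5.3) give

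$$c\,\ell\,w_*^2\le C\ell^{1.6}w_* .$$

This is false for small $\ell$, because $w_*\ge c\ell^{1/2}$. Hence $w\sim w_*$. In particular $\beta_c=\beta_0$, which proves Theorem 2.1(a). Part (c) is then (3.12).

Finally, take $\ell=0$ and $T=h^{-2/3}$. Then $\mu\in\mathcal W_T$, and (5.2) gives $bw^3+\alpha_5w^5\sim\alpha_0h$. Since $w\to0$ and $m=(w-h)/\beta$, the exponents $1/3$ and $1/5$ follow. □

**6. The discontinuous transition.** Throughout Sections 6.1 and 6.2, $h=0$. For $\Delta>\Delta_{\rm tri}$ we must rule out a continuous onset of magnetization just before the jump. We do this by showing that a small magnetization is exactly zero.

6.1. *A criterion for zero magnetization.* Given the spins, open each edge joining two equal nonzero spins independently with probability $1-e^{-\beta/d}\le\beta/d$. In a box with plus boundary conditions, the clusters of nonzero spins that do not meet the boundary carry independent uniform signs [13]. Thus the magnetization at 0 is the probability that 0 is joined to the boundary. Moreover, the probability that every point of a set $A$ is joined to the boundary is at most the expectation of $\sigma_A=\prod_{x\in A}\sigma(x)$.

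We use the binary-tree construction of Sznitman [20]; see also [18].

LEMMA 6.1. *For integers $L,n\ge1$, there is a family $\mathcal A_n$ of at most $(300L)^{d2^n}$ sets, each consisting of $2^n$ even sites, with the following properties:*

(a) *For $x\in A\in\mathcal A_n$, the other points of $A$ form groups $j=1,\dots,n$. Group $j$ has $2^{j-1}$ points, all at distance at least $10^jL/2$ from $x$.*

(b) *$m\le\sum_{A\in\mathcal A_n}\min\{\langle\sigma_A\rangle,\pi(A)\}$, where $\pi(A)$ is the probability that every point of $A$ starts an open self-avoiding path of plus spins with $L$ steps.*

PROOF. A set of level 0 rooted at $x$ is $\{x\}$. A set of level $j$ rooted at $x$ is the union of two sets of level $j-1$, rooted at $x$ and at some $x'$ with $|x'-x|=10^jL$. Let $\mathcal A_n$ consist of the sets of level $n$ rooted at 0. Their number is at most $\prod_{j\le n}(3\cdot10^jL)^{d2^{n-j}}\le(300L)^{d2^n}$. Part (a) follows from the triangle inequality.

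In a large box, a cluster joining 0 to the boundary contains a member of $\mathcal A_n$. A union bound and the infinite-volume limit give (b). □

6.2. *Two gaps in the magnetization.* The first gap applies near the tricritical point.

LEMMA 6.2. *Assume* (4.7). *If $\beta m\le\frac14\eta T^{-1/4}$, then $m=0$.*

PROOF. Let $\sigma_0$ have the plus state as its law. Run two chains $\theta$ and $\theta'$ with the same noise, started from $\pm\beta J\sigma_0+V_0$. Put $t_*=\lfloor\frac12QT\log T\rfloor$ and $n_*=\lceil d^2T\rceil$. Call the period $i<n_*$ *good for $x$* if

$$|\Phi_s(\theta_{it_*})(y)|\le\eta T^{-1/4}\qquad\text{for }T\le s\le t_*,\quad|y-x|\le n_*t_*,$$

and the same holds for $\theta'$. Let $\mathcal B_x$ be the event that some period is not good for $x$.

Condition on the start of a good period, and subtract the decompositions (3.2) of the two chains. Apply Lemma 4.4(b), (3.8) and (3.4) within the backward cone of $(n_*t_*,x)$. On the event that all periods so far are good, one period multiplies the supremum over this cone of the $L^{q_0}$ norm of $\theta-\theta'$ by at most

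$$Cv(t_*)\,t_*^{B_0+1}\big[e^{-\eta t_*/2T}+\kappa(t_*/2)\big].$$

We choose $Q$ so that $\eta Q/4>2(B_0+1+N/c_0)+1$. This factor is then at most $1/e$, provided that $a$ and $T_1$ are large. By spin-flip symmetry, the quantity $\psi_x=\mathbb E[\sigma_{n_*t_*+1}(x)\mid\sigma_0]$ satisfies

$$|\psi_x|\le Ce^{-n_*}+\mathbb P(\mathcal B_x\mid\sigma_0).\tag{6.1}$$

Take $L=10n_*t_*$ and $A'\subset A\in\mathcal A_n$. We claim that

$$\mathbb P\Big(\bigcap_{x\in A'}\mathcal B_x\Big)\le e^{-n_*|A'|}.\tag{6.2}$$

Suppose that $\mathcal B_x$ occurs, and let $j=\lceil T^{0.01}\rceil$. As in (5.1), there are $i$, $s$ and $y$ for which

$$X_x=\beta\,\mathbb E\big[J^{j+1}(\sigma_{it_*+s-j}-m)(y)\mid\theta_{it_*}\big],$$

or its analogue for $\theta'$, has modulus at least $\frac12\eta T^{-1/4}$. Give $x$ the label consisting of $i$, $s$, the parity of $y$ and the choice of chain. There are at most $d^2T^3$ labels.

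Fix the label, the site $y$ and the sign of $X_x$ for each $x\in A'$. Some label is shared by $r\ge|A'|/d^2T^3$ points. The signed sum of their variables $X_x$ is the conditional expectation of a linear function of the spins on one sublattice at one time. By Jensen's inequality, (2.2), (2.3) and Lemma 6.1(a), this sum is subgaussian with variance parameter at most $Crd^{-10}T^{-10}$. The fixed choice therefore has probability at most $\exp(-cd^8T^6|A'|)$. There are at most $(dT)^{Cd|A'|}$ choices, and (6.2) follows.

The dynamics has finite range. Given $\sigma_0$, the spins $\sigma_{n_*t_*+1}(x)$, $x\in A$, are therefore independent, and so are the events $\mathcal B_x$. From (6.1) and (6.2) we obtain

$$\langle\sigma_A\rangle=\mathbb E\prod_{x\in A}\psi_x\le(Ce^{-n_*})^{|A|}.$$

Since $Ce^{-n_*}(300L)^d<1$, Lemma 6.1 gives $m=0$ on letting $n\to\infty$. □

The second gap holds for all $\beta$ and $\Delta$ and does not use the dynamics.

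LEMMA 6.3. *There is an absolute $C$ with the following property. Given $\delta>0$, if $d$ is large enough and $\beta s_\Delta\exp[\beta(m+Cd^{-1/4})]\le1-\delta$, then $m=0$.*

PROOF. Take $L=\lfloor d^{3/2}\rfloor$ and $A\in\mathcal A_n$. Fix a self-avoiding path of $L$ steps from each point of $A$. Let $S$ consist of the first $L$ vertices of each path. By (2.3), Lemma 6.1(a) and the Cauchy–Schwarz inequality,

$$(1_S,J^2(1-J)^{-1}1_S)\le Cd^{-1/2}|S|,\qquad(1_S,J1_S)\le Cd^{-1/4}|S|.$$

Condition on the spins outside $S$. Jensen's inequality bounds the conditional partition function from below by $(1+2e^{-\Delta})^{|S|}$. Together with (2.2), this gives

$$\mathbb P(\sigma=1\text{ on }S)\le(s_\Delta/2)^{|S|}e^{2\beta(1_S,J1_S)}\big\langle e^{\beta(J1_S,\sigma)}\big\rangle\le\big[\tfrac12s_\Delta e^{\beta(m+Cd^{-1/4})}\big]^{|S|}.$$

There are at most $(2d)^{|S|}$ choices of paths. Given the spins, each choice is open with probability at most $(\beta/d)^{|S|}$. Hence $\pi(A)\le(1-\delta)^{L|A|}$. For large $d$ we have $(300L)^d(1-\delta)^L<1$, so Lemma 6.1 gives $m=0$. □

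6.3. *Completion of the proofs of Theorems 2.1 and 2.2.* We treat two ranges of $\Delta$.

*The range $0<\Delta-\Delta_{\rm tri}\le\delta_0$.* Here $\delta_0$ is small and independent of $d$. The coefficient $b$ is negative, and $|b|$ is comparable to $\Delta-\Delta_{\rm tri}$. Put $T=(20b)^{-2}$, which exceeds $T_1$ if $\delta_0$ is small. In the variables $w=T^{-1/4}x$, $\ell=l/T$ and $h=T^{-5/4}y$, equation (5.2) becomes

$$\alpha_0y+\alpha_1lx+\tfrac1{20}x^3-\alpha_5x^5=O(T^{-1/4}).\tag{6.3}$$

This holds for $|l|\le1$ and $0\le y\le1$, and then $0\le x\le C$ with $C$ absolute. The coefficients $\alpha_0,\alpha_1,\alpha_5$ are close to $1,\frac13,\frac1{180}$.

For $l=-1$ and $y=0$, the left side of (6.3) is at most $-x/10$. Hence $x=O(T^{-1/4})$, and Lemma 6.2 gives $m=0$.

Next let $l\in[-2l_0,-l_0]$ and $y=l_0^{5/4}$. For $0\le x\le2$, the left side of (6.3) is at least $\alpha_0l_0^{5/4}-Cl_0^{3/2}$. If $l_0$ is small, this forces $x\ge2$. Suppose that $m=0$ at $l=-l_0$, $y=0$. Then $m=0$ at $y=0$ throughout the interval, and (2.1) and (5.3) give

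$$c\,l_0\le C\,l_0^{5/4}$$

with absolute constants. We fix $l_0$ so small that this is false. Thus $m>0$ at $l=-l_0$, $y=0$, and

$$-1/T\le\beta_c-\beta_0\le-l_0/T .$$

For $\beta$ slightly larger than $\beta_c$, condition (4.7) holds and $m>0$. Lemma 6.2 then gives $\beta m>\frac14\eta T^{-1/4}$. By right-continuity and Proposition 5.1,

$$\tfrac14\eta T^{-1/4}\le\beta_c\,m(\beta_c,\Delta,0)\le CT^{-1/4}.$$

Since $T^{-1/4}=(20|b|)^{1/2}$, this proves Theorem 2.1(b) in this range, as well as the last assertion of Theorem 2.2.

*The range $\Delta\ge\log4+\delta_0/2$.* By (3.12), this covers all remaining values of $\Delta$. Let $I_\Delta$ be the Cramér rate function of $p(\cdot|0)$. There is $\delta>0$ such that each $\Delta$ in this range admits a value $\beta_+\ge1$ with

$$\beta_+s_\Delta e^{2\delta\beta_+}\le1-\delta,\qquad\max_z\{\beta_+z^2/2-I_\Delta(z)\}\ge\delta\beta_+ .\tag{6.4}$$

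For large $\Delta$, take $\beta_+=3\Delta$ and $z=1$. For bounded $\Delta$, use compactness and [11, Theorem 3.8]. That theorem states that, for $\Delta>\log4$, the maximizers of $\beta z^2/2-I_\Delta(z)$ leave 0 at a value of $\beta$ strictly smaller than $1/s_\Delta$.

By the first inequality in (6.4) and Lemma 6.3, $m$ takes no value in $(0,\delta]$ for $\beta\le\beta_+$. The threshold dimension here does not depend on $\Delta$.

If $m$ vanished for all $\beta<\beta_+$, then (2.2) and (2.3) would give $e\le C(\beta d)^{-1/2}$ there. It would follow that $\Pi(\beta_+)-\Pi(0)\le C\sqrt{\beta_+/d}$. The Gibbs variational principle, applied to product measures, bounds the same difference from below by the maximum in (6.4). For large $d$ this is a contradiction.

Thus $\beta_c<\beta_+$, and right-continuity gives $m(\beta_c,\Delta,0)\ge\delta$. The proofs of Theorems 2.1 and 2.2 are complete. □
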